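\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand\Ca{{\mathcal C}}
\newcommand\Oo{{\mathcal O}}
\newcommand\Ag{{\mathcal A}_g}
\newcommand\Dy{{\mathbb D}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\im{\operatorname{Im}}
\newcommand\res{\operatorname{Res}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Fr{\operatorname{Fr}}

\begin{document}

\title[Ekedahl--Oort strata and the Torelli locus]
{Ekedahl--Oort strata, double coverings\\
and the Torelli locus in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space of principally polarized abelian varieties of dimension
$g$ in positive characteristic has $2^g$ Ekedahl--Oort strata. We prove
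that in characteristic two almost all of them are disjoint from the closed
Torelli locus. The proportion of those meeting it is at most
$Ce^{-c\sqrt g}$, where $C$ and $c$ are positive absolute constants.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the question of which group schemes occur as the
$p$-torsion of a Jacobian in characteristic $p$ (see \cite{Pr} for a
survey). The $p$-torsion divides the moduli space $\Ag$ into $2^g$
non-empty strata, the Ekedahl--Oort strata (\cite{Oo}). Most of them have
codimension close to $g^2/4$, whereas the Torelli locus has dimension
$3g-3$, so one expects most of them to contain no Jacobian. A dimension
count cannot prove this, since many special curves lie in strata of very
large codimension. Our purpose is to prove it for $p=2$, in the form:
$$
\frac{\#\{\text{strata of $\Ag$ meeting the closed Torelli locus}\}}{2^g}
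\,\leq\, Ce^{-c\sqrt g}
$$
(Theorems~\ref{thm:smooth} and~\ref{thm:closed}).

General restrictions on the $p$-torsion of Jacobians were found by Ekedahl
(\cite{Ek}) and Re (\cite{Re}). They concern curves whose Cartier operator
has small rank or small order of nilpotence, which is far from the behaviour
of a typical stratum. In characteristic two the exact regular differentials
are the sections of a theta characteristic (\cite{SV}), so Clifford's theorem
bounds the $a$-number by $(g+1)/2$. Asymptotically this excludes one half of
the strata for smooth curves, and we know of no earlier result that excludes
a larger proportion.

The strata containing hyperelliptic curves in characteristic two were
determined by Elkin and Pries (\cite{EP}). Booher, Groen and Kramer-Miller
(\cite{BGK}) determined the type of a double covering of an ordinary curve
and gave bounds for it over an arbitrary base. The idea of following the
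Dieudonn\'e module of such a covering through the orders of the poles of
differentials at the branch points comes from these papers and from that of
Booher and Cais (\cite{BC}). For our problem a pointwise approximation is
too weak to give the above rate, and we need an estimate in total variation.

In \S2 we index members of the canonical filtration of a curve by dyadic
numbers and describe them by means of the Cartier operator and a residue
pairing. In \S3 we show that a curve lying in a typical stratum would be a
double covering in which both the genus of the base and the number of branch
points are small compared with $\sqrt g$ (Proposition~\ref{prop:small}).

The main estimate is proved in \S4. It compares the canonical filtration of
a double covering with an explicit filtration whose dimensions depend only
on the ramification and on the genus of the base
(Theorem~\ref{thm:comparison}). In \S5 we deduce from it that these
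coverings occupy very few strata. Our method does not apply in odd
characteristic, and we do not claim that the rate $e^{-c\sqrt g}$ is optimal.

The base field $k$ will be algebraically closed of characteristic two.
Unless otherwise stated, curves are smooth, connected and projective.

\section{Final types and the Cartier operator}

\subsection{Preliminaries}\hfill

\begin{defn}
A final type of length $g$ is a function
$\nu\colon\{0,\dots,g\}\to{\mathbb Z}$ such that $\nu(0)=0$ and
$\nu(i)-\nu(i-1)\in\{0,1\}$ for $1\leq i\leq g$.
\end{defn}

By \cite{Oo}, the $2^g$ final types classify the group schemes occurring as
the $2$-torsion of principally polarized abelian varieties of dimension $g$,
and hence index the strata of $\Ag$. We recall how the type of a Jacobian is
computed.

Let $X$ be a curve of genus $g$ and set $H=H^1_{\rm dR}(X)$ and
$\Omega=H^0(X,\omega_X)$. The space $H$, with its operators $F$ and $V$, is
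the Dieudonn\'e module of the $2$-torsion of the Jacobian (\cite{Od}). One
has $\Ker F=\im V=\Omega$ and $\Ker V=\im F$, and the restriction of $V$ to
$\Omega$ is the Cartier operator $\Ca$. The cup product is a perfect pairing
such that $\Omega^\perp=\Omega$. It induces Serre duality between $\Omega$
and $H/\Omega=H^1(X,\Oo_X)$, and it satisfies:
\begin{equation}\label{eq:adjoint}
\langle Fu,v\rangle\,=\,\langle u,Vv\rangle^2
\end{equation}

The subspaces obtained from $H$ by repeatedly applying $N\mapsto V(N)$ and
$N\mapsto N^\perp$ form a chain, called the canonical filtration. The final
type $\nu$ of $X$ satisfies:
\begin{equation}\label{eq:nu}
\nu(\dim N)\,=\,\dim \Ca(N)
\end{equation}
for every member $N\subseteq\Omega$ of this filtration (\cite{Oo,vdG}).

We write $K=\Ker(\Ca\vert_\Omega)$ for the space of exact regular
differentials. Its dimension $a=g-\nu(g)$ is the $a$-number of $X$. If $\Fr$
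is the absolute Frobenius and $B_X$ is the sheaf of locally exact
differentials, there are exact sequences:
$$
0\to\Oo_X\to\Fr_*\Oo_X\to B_X\to0\,,\qquad
0\to B_X\to\Fr_*\omega_X\overset{\Ca}\to\omega_X\to0
$$
Thus $B_X$ is a line bundle with $\chi(B_X)=0$, that is, of degree $g-1$,
and $h^0(B_X)=a$. The first sequence gives an injective semilinear map
$\delta\colon K\to H^1(X,\Oo_X)$. For $\eta\in K$ and $\omega\in\Omega$ we
set $[\eta,\omega]=\langle\delta\eta,\omega\rangle$. Explicitly, let
$\eta=dh$ and choose for each $Q\in X$ a Laurent series $z_Q$ such that
$h-z_Q^2$ is regular at $Q$. Then:
\begin{equation}\label{eq:residue}
[\eta,\omega]\,=\,\sum_{Q\in X}\res_Q(z_Q\,\omega)
\end{equation}
Since $k$ is perfect, semilinear maps send subspaces to subspaces and obey
the usual dimension formulas.

\begin{lem}\label{lem:psi}
For a subspace $N\subseteq\Omega$ let $\Psi(N)=V(N^\perp)$. Then:
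$$
\Psi(N)\,=\,\{\omega\in\Omega\;\vert\;[\eta,\omega]=0
\text{ for all }\eta\in N\cap K\}
$$
In particular, $\dim\Psi(N)=g-\dim N+\dim\Ca(N)$. Moreover,
$\Psi(\Omega)=\Ca(\Omega)$.
\end{lem}

\begin{proof}
By~(\ref{eq:adjoint}) one has $V(N^\perp)=(F^{-1}N)^\perp$. Since $F^{-1}N$
contains $\Omega$, this is the annihilator in $\Omega$ of $F^{-1}N/\Omega$.
The operator $F$ induces an injection $H^1(X,\Oo_X)\to H$ whose image meets
$\Omega$ in $K$. It sends $\delta\eta$ to $\eta$. Indeed, if
$\eta=du_\alpha$ on an open covering and
$u_\alpha-u_\beta=z_{\alpha\beta}^2$, then the de Rham cocycles
$(z_{\alpha\beta}^2,0)$ and $(0,\eta)$ are cohomologous. Therefore
$F^{-1}N/\Omega=\delta(N\cap K)$, which proves the first two claims. The
last one follows from $\Omega^\perp=\Omega$.
\end{proof}

\subsection{The dyadic chain of a curve}\hfill

Let $\Dy$ be the set of dyadic rational numbers in $[0,1]$.

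\begin{defn}
The subspaces $N(x)\subseteq\Omega$, for $x\in\Dy$, are defined by $N(0)=0$,
$N(1)=\Omega$ and:
$$
N(x/2)\,=\,\Ca\big(N(x)\big)\,,\qquad N(1-x/2)\,=\,\Psi\big(N(x)\big)
$$
\end{defn}

This is a definition by induction on the denominator. The two rules overlap
only at $1/2$, where they agree by Lemma~\ref{lem:psi}. Since $\Ca$
preserves inclusions and $\Psi$ reverses them, $N(x)$ increases with $x$.
Every $N(x)$ belongs to the canonical filtration, so the function
$f(x)=\dim N(x)$ satisfies:
\begin{equation}\label{eq:f}
f(x/2)\,=\,\nu\big(f(x)\big)\,,\qquad f(1-x/2)\,=\,g-f(x)+f(x/2)
\end{equation}

\section{Double coverings}

\subsection{Curves with large $a$-number}\hfill

A typical final type has $a$-number close to $g/2$. For a curve of such a
type, $B_X$ is nearly extremal in Clifford's theorem, and a classical
argument produces a double covering.

\begin{prop}\label{prop:double}
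If $3a\geq g+4$, there is a separable morphism $\pi\colon X\to Y$ of degree
two onto a curve of genus $\gamma\leq (g+1)/2-a$.
\end{prop}

\begin{proof}
Let $r=a-1$. We have $3r\geq g+1$, and Clifford's theorem for $B_X$ gives
$2r\leq g-1$. Hence $r\geq2$. The moving part of $\vert B_X\vert$ has degree
$d\leq g-1$ and maps $X$ onto a non-degenerate, possibly singular, curve in
${\mathbb P}^r$. The image has degree at least $r$ and $d<3r$, so the map
has degree one or two.

If it is birational, then Castelnuovo's bound, which is valid in every
characteristic (\cite{Ra}), reads:
$$
g\,\leq\,\sum_{j\geq1}\max\{0,\,d-1-j(r-1)\}
$$
The terms with $j\geq3$ vanish, so that
$g\leq(g-1-r)+(g-2r)\leq g-2$, which is absurd.

Thus we obtain a morphism $\pi$ of degree two onto the normalization $Y$ of
the image. The hyperplane bundle of $Y$ has degree at most $(g-1)/2$ and at
least $a$ independent sections. It is non-special, since otherwise
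Clifford's theorem would give $4r\leq g-1$. By Riemann--Roch,
$a\leq(g+1)/2-\gamma$. In particular $\gamma<g$, so $\pi$ is separable.
\end{proof}

\subsection{Differentials coming from the base}\label{subsec:base}\hfill

In this part $\pi\colon X\to Y$ is any separable double covering of a curve
of genus $\gamma$, with branch points $P_1,\dots,P_b$ and $b\geq1$. Let
$Q_i$ be the point over $P_i$. By Artin--Schreier theory, the exponent of
the different at $Q_i$ is $d_i+1$, with $d_i$ odd and positive (\cite{St},
Proposition~3.7.8). Hence, for a differential $\omega$ on $Y$:
\begin{equation}\label{eq:ord}
\ord_{Q_i}\pi^*\omega\,=\,2\ord_{P_i}\omega+d_i+1
\end{equation}
The divisor $E=\sum_i\frac{d_i+1}2P_i$ has degree $g+1-2\gamma$ by the
Hurwitz formula. We shall also use:
\begin{equation}\label{eq:S}
S\,:=\,\sum_i d_i/2\,=\,g+1-2\gamma-b/2
\end{equation}

\begin{defn}
For $x\in\Dy$ we set $j_i(x)=\lfloor xd_i/2\rfloor$ and:
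$$
D(x)\,=\,\sum_i\big(1+j_i(x)\big)P_i\,,\qquad
W(x)\,=\,\pi^*H^0\big(Y,\omega_Y(D(x))\big)
$$
\end{defn}

Since $0<D(x)\leq D(1)=E$, the $W(x)$ form an increasing family of subspaces
of $\Omega$, and:
\begin{equation}\label{eq:dimW}
\dim W(x)\,=\,\gamma-1+b+\sum_i\lfloor xd_i/2\rfloor\,,\qquad
\dim W(1)\,=\,g-\gamma
\end{equation}
Because $d_i$ is odd, $xd_i/2$ is not an integer unless $x=0$. It follows
that $j_i(x/2)=\lfloor j_i(x)/2\rfloor$ and
$j_i(1-x/2)=(d_i-1)/2-\lceil j_i(x)/2\rceil$; that is:
\begin{equation}\label{eq:D}
D(x/2)\,=\,\lceil D(x)/2\rceil\,,\qquad
D(1-x/2)\,=\,E-\lfloor D(x)/2\rfloor
\end{equation}

The next two lemmas say that $W(x)$ satisfies the same recursion as $N(x)$,
up to errors that come from fixed vector spaces of dimension at most
$\gamma$.

\begin{lem}\label{lem:CW}
One has $\Ca(W(x))\subseteq W(x/2)$, and there are isomorphisms:
$$
W(x/2)/\Ca(W(x))\,\simeq\,H^1\big(Y,B_Y(\lfloor D(x)/2\rfloor)\big)
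$$
compatible with the natural maps as $x$ increases. The right-hand sides are
quotients of $H^1(Y,B_Y)$, which has dimension at most $\gamma$, and they
vanish when $\deg\lfloor D(x)/2\rfloor\geq\gamma$.
\end{lem}

\begin{proof}
For a local parameter $s$ one has $\Ca\big((u^2+sv^2)ds\big)=v\,ds$. Hence,
for every divisor $D>0$, the sequence:
$$
0\to B_Y(\lfloor D/2\rfloor)\to\Fr_*\big(\omega_Y(D)\big)
\overset{\Ca}\to\omega_Y(\lceil D/2\rceil)\to0
$$
is exact. Since $H^1(Y,\omega_Y(D))=0$ and $\Ca$ commutes with $\pi^*$, the
connecting map gives the isomorphism. The remaining claims follow from
$h^1(B_Y)=h^0(B_Y)\leq\gamma$ and $\deg B_Y=\gamma-1$.
\end{proof}

\begin{lem}\label{lem:PsiW}
There is a subspace $G$, with $W(1/2)\subseteq G\subseteq W(1)$ and
$\dim G/W(1/2)\leq\gamma$, such that for all $x\in\Dy$:
$$
\Psi(W(x))\cap W(1)\,=\,W(1-x/2)+G
$$
\end{lem}

\begin{proof}
Let $s_i$ be a local parameter at $P_i$, and let $\Pi(x)$ be the space of
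polar parts spanned by:
$$
s_i^{-j-1}ds_i\qquad(1\leq i\leq b,\quad 1\leq j\leq j_i(x),\quad
j\text{ odd})
$$
An element $p\in\Pi(1)$ is written uniquely as $(dh_1,\dots,dh_b)$, where
$h_i$ is a combination of odd negative powers of $s_i$.
By~(\ref{eq:ord}), $\pi^*dh_i$ is regular at $Q_i$. Hence there is a Laurent
series $z_i$, unique up to a regular one, such that $\pi^*h_i-z_i^2$ is
regular. The order of the pole of $z_i$ at $Q_i$ equals that of $h_i$ at
$P_i$. We obtain a semilinear map:
$$
\lambda\colon\Pi(1)\longrightarrow W(1)^*\,,\qquad
\lambda(p)(\pi^*\omega)\,=\,\sum_i\res_{Q_i}(z_i\,\pi^*\omega)
$$

We claim that the annihilator of $\lambda(\Pi(x))$ is $W(1-x/2)$. Let
$0\neq\pi^*\omega\in W(1)$. The integers $v_i=\ord_{Q_i}\pi^*\omega$ are even
and non-negative. By~(\ref{eq:ord}) and~(\ref{eq:D}), $\pi^*\omega$ lies in
$W(1-x/2)$ if and only if $v_i\geq j_i(x)$ for all $i$. In that case all the
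above residues vanish for $p\in\Pi(x)$. If instead $v_i<j_i(x)$ for some
$i$, take $p=s_i^{-j-1}ds_i$ with $j=v_i+1$. Then $p\in\Pi(x)$ and
$z_i\pi^*\omega$ has a simple pole, so $\lambda(p)(\pi^*\omega)\neq0$. This
proves the claim. The case $x=1$ shows that $\lambda$ is injective, since
$\Pi(1)$ and $W(1)/W(1/2)$ both have dimension $\deg\lfloor E/2\rfloor$.

Next, let $\eta=dh$ be an exact form in $H^0(Y,\omega_Y(E))$. Its polar part
$p$ lies in $\Pi(1)$. At each $P\in Y$, the function $h$ is the sum of a
square $w_P^2$, of a regular series and, if $P=P_i$, of $h_i$. The trace
formula for residues (\cite{Se}, Chapter~II) gives:
$$
\sum_{\pi(Q)=P}\res_Q\pi^*(w_P\,\omega)\,=\,2\res_P(w_P\,\omega)\,=\,0
$$
Therefore, by~(\ref{eq:residue}),
$[\pi^*\eta,\pi^*\omega]=\lambda(p)(\pi^*\omega)$ for all
$\pi^*\omega\in W(1)$.

Let $U\subseteq\Pi(1)$ be the space of polar parts of such forms $\eta$.
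These forms are the sections of $B_Y(\lfloor E/2\rfloor)$, which form a
space of dimension at least $\deg\lfloor E/2\rfloor$, and those without
poles form a subspace of dimension at most $\gamma$. Thus $U$ has
codimension at most $\gamma$ in $\Pi(1)$. Let $G\subseteq W(1)$ be the
annihilator of $\lambda(U)$; it contains $W(1/2)$ with codimension at most
$\gamma$. By Lemma~\ref{lem:psi}, $\Psi(W(x))\cap W(1)$ is the annihilator
of $\lambda(\Pi(x)\cap U)=\lambda(\Pi(x))\cap\lambda(U)$, which is
$W(1-x/2)+G$.
\end{proof}

\subsection{The genus of the base and the number of branch points}\hfill

When $\nu$ is chosen at random, $2\nu(i)-i$ is a simple random walk. We now
see that a large value of $\gamma$ or $b$ forces a large deviation of this
walk.

\begin{prop}\label{prop:small}
Let $1\leq T\leq g/100$, and let $X$ be a curve of genus $g$ whose final
type satisfies:
\begin{equation}\label{eq:balanced}
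2\nu(i)-i\,\leq\,\sqrt{Ti}\qquad\text{for }0\leq i\leq g
\end{equation}
Then $X$ is a separable double covering, with $b\geq1$ branch points, of a
curve of genus $\gamma$, where $\gamma\leq64T$ and $b\leq2T$.
\end{prop}

\begin{proof}
The case $i=g$ gives $a\geq 9g/20$. Since $g\geq100$,
Proposition~\ref{prop:double} applies and yields a covering with
$\gamma\leq g/20+1/2\leq g/16$. It is ramified, because $g+1-2\gamma>0$.

The residues of the forms in $H^0(Y,\omega_Y(D(0)))$ fill a hyperplane of
$k^b$, and $\Ca$ acts on residues by taking square roots. Hence
$f(2^{-n})\geq b-1$ for all $n$. For large $n$ the number $i=f(2^{-n})$ is
constant, so $\nu(i)=i$, and~(\ref{eq:balanced}) gives $i\leq T$. Thus
$b\leq T+1\leq2T$.

To bound $\gamma$ we may assume that $\gamma\geq b$. Then
$S\geq g-5\gamma/2\geq3g/4$. Choose $n$ such that $z=g/2^n$ satisfies
$2\gamma\leq z<4\gamma$, and note that $n\geq3$. For $x\geq2^{1-n}$ we have
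$xS\geq3\gamma$, and so:
$$
\deg\lfloor D(x)/2\rfloor\,\geq\,(xS-b)/2\,\geq\,\gamma
$$
By Lemma~\ref{lem:CW}, $N(2^{-n})$ contains $\Ca^n(W(1))=W(2^{-n})$. It
follows from~(\ref{eq:dimW}) that:
$$
f(2^{-n})\,\geq\,\gamma-1+2^{-n}S\,\geq\,z+\tfrac{11}{16}\gamma-1
$$

On the other hand, let $\rho_j=f(2^{-j})^{1/2}$. By~(\ref{eq:f})
and~(\ref{eq:balanced}), we have
$\sqrt2\,\rho_{j+1}\leq\rho_j+\frac12\sqrt T$. By induction,
$\rho_j\leq\sqrt{g/2^j}+\frac54\sqrt T$, whence:
$$
f(2^{-n})\,\leq\,z+5\sqrt{\gamma T}+\tfrac{25}{16}T
$$
The two bounds give $11\gamma\leq80\sqrt{\gamma T}+41T$, which implies
$\gamma<64T$.
\end{proof}

\section{Comparison of the two chains}

The errors of Lemmas~\ref{lem:CW} and~\ref{lem:PsiW} are propagated by $\Ca$
and $\Psi$. We shall bound their effect in two ways. One bound is efficient
after few steps, and the other is independent of the number of steps.

\subsection{Chains of subspaces}\hfill

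A chain of length $L$ is a sequence $A=(A_0\subseteq\dots\subseteq A_L)$ of
subspaces of $\Omega$. It gives rise to the chains $\Ca A=(\Ca(A_j))_j$ and
$\Psi A=(\Psi(A_{L-j}))_j$. For two chains of length $L$ and $r\geq0$, we
set:
$$
\begin{aligned}
\Delta(A,A')\,&=\,\sum_{j=1}^L
\big\vert\dim A_j/A_{j-1}-\dim A'_j/A'_{j-1}\big\vert\\
\Delta_r(A,A')\,&=\,\sum_w\Delta(wA,wA')
\end{aligned}
$$
where $w$ runs over the $2^r$ words of length $r$ in $\Ca$ and $\Psi$. Each
$\Delta_r$ is symmetric, satisfies the triangle inequality, and is additive
when both chains are cut at the same index. Furthermore:
\begin{equation}\label{eq:Delta}
\Delta_{r+1}(A,A')\,=\,\Delta_r(\Ca A,\Ca A')+\Delta_r(\Psi A,\Psi A')
\end{equation}

\begin{defn}
A system of vector spaces $M_0\to\dots\to M_L$ has width at most $u$ if it
is isomorphic to a system $(R_j/R'_j)_j$, where $R'_j\subseteq R_j$ are
increasing sequences of subspaces of a vector space of dimension at most
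$u$. The width of a termwise inclusion of chains $A\subseteq A'$ is that of
the system $(A'_j/A_j)_j$.
\end{defn}

Having width at most $u$ is preserved by subsystems, quotient systems and
Frobenius twists. It is also preserved by duality, with the indices
reversed, as one sees by taking annihilators of $R_j$ and $R'_j$.

\begin{lem}\label{lem:propagation}
If $A\subseteq A'$ is an inclusion of chains of length $L$ and of width at
most $u$, then:
$$
\Delta_r(A,A')\,\leq\,2u\,\min\{2^r,L+1\}
$$
\end{lem}

\begin{proof}
Let $M_j=A'_j/A_j$, and call $\sum_j\dim M_j$ the mass of the inclusion. It
is at most $u(L+1)$. We have:
$$
\Delta(A,A')\,=\,\sum_j\vert\dim M_j-\dim M_{j-1}\vert
$$
This is at most twice the mass. It is also at most $2u$, since $\dim M_j$ is
the difference of two increasing sequences with values in $[0,u]$.

Consider the exact sequence of systems:
$$
0\to(A'_j\cap K)/(A_j\cap K)\to A'_j/A_j\to\Ca(A'_j)/\Ca(A_j)\to0
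$$
By Lemma~\ref{lem:psi}, its first term is dual, up to a Frobenius twist, to
$\Psi(A_j)/\Psi(A'_j)$. Hence the inclusions $\Ca A\subseteq\Ca A'$ and
$\Psi A'\subseteq\Psi A$ have width at most $u$, and their masses add up to
that of $A\subseteq A'$. After $r$ steps we obtain $2^r$ inclusions of width
at most $u$ and of total mass at most $u(L+1)$. Both bounds follow.
\end{proof}

\subsection{The main estimate}\hfill

Let $\pi\colon X\to Y$ be as in \S\ref{subsec:base}. For $n\geq0$ consider
the following chains of length $2^n$:
$$
N^n\,=\,\big(N(j/2^n)\big)_j\,,\qquad W^n\,=\,\big(W(j/2^n)\big)_j
$$

\begin{thm}\label{thm:comparison}
If $\gamma\leq m$ and $b\leq m$, then for all $n\geq0$:
$$
\Delta(N^n,W^n)\,\leq\,36\,m\,2^{n/2}
$$
\end{thm}

\begin{proof}
Let $s\geq1$. The two halves of $N^s$ are $\Ca N^{s-1}$ and $\Psi N^{s-1}$.
Let $W^s_-$ and $W^s_+$ be the two halves of $W^s$. By Lemma~\ref{lem:CW},
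the inclusion $\Ca W^{s-1}\subseteq W^s_-$ has width at most $\gamma$. By
Lemma~\ref{lem:PsiW}, there are inclusions:
$$
W^s_+\,\subseteq\,\Psi W^{s-1}\cap W(1)\,\subseteq\,\Psi W^{s-1}
$$
The system of quotients of the first one is a quotient of the constant
system $G/W(1/2)$. That of the second one is a subsystem of the constant
system $\Omega/W(1)$. So both have width at most $\gamma$.

All these chains have length $2^{s-1}$. The triangle inequality,
formula~(\ref{eq:Delta}) and three applications of
Lemma~\ref{lem:propagation} now give:
$$
\Delta_r(N^s,W^s)\,\leq\,\Delta_{r+1}(N^{s-1},W^{s-1})
+6\gamma\min\{2^r,2^s\}
$$
Take $r=n-s$ and add these inequalities for $1\leq s\leq n$. Since
$\sum_s\min\{2^{n-s},2^s\}\leq4\cdot2^{n/2}$, we obtain:
$$
\Delta(N^n,W^n)\,\leq\,\Delta_n(N^0,W^0)+24\gamma\,2^{n/2}
$$
The chain $(0\subseteq W(1))$ is included in $N^0$ with width at most
$\gamma$, and in $W^0$ with width at most $\gamma-1+b$. By
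Lemma~\ref{lem:propagation},
$\Delta_n(N^0,W^0)\leq8\gamma+4(b-1)\leq12m$, and the theorem is proved.
\end{proof}

\begin{rem}
For $\gamma=0$ and $b=1$ all the errors in this proof vanish. Then
$f(x)=\lfloor x(2g+1)/2\rfloor$, and~(\ref{eq:f}) gives
$\nu(i)=\lfloor i/2\rfloor$. This agrees with the type of hyperelliptic
curves of $2$-rank zero computed in \cite{EP}.
\end{rem}

\section{The strata meeting the Torelli locus}

\subsection{Smooth curves}\hfill

\begin{prop}\label{prop:count}
Let $m=10^{-4}\sqrt g$. For $g$ large enough, the curves of genus $g$ that
are separable double coverings with $\gamma\leq m$ and $1\leq b\leq m$ have
at most $2^ge^{-\sqrt g}$ different final types.
\end{prop}

\begin{proof}
Choose $L=2^n$ with $g/(8m)<L\leq g/(4m)$. To a curve as in the statement we
attach the integers:
$$
\ell_j\,=\,f\Big(\frac jL\Big)-f\Big(\frac{j-1}L\Big)\,,\qquad
u_j\,=\,f\Big(\frac j{2L}\Big)-f\Big(\frac{j-1}{2L}\Big)
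$$
for $1\leq j\leq L$. We first count the vectors $u=(u_j)$ that occur, and
then the final types corresponding to each of them.

By~(\ref{eq:dimW}), the increments of $\dim W(x)$ depend only on the
multiset $\{d_i\}$. The numbers $(d_i+1)/2$ form a partition of an integer
not exceeding $g+1$. An integer $h$ has at most $e^{\pi\sqrt{2h/3}}$
partitions, so for large $g$ there are at most $e^{3\sqrt g}$ multisets.
Once the multiset is fixed, Theorem~\ref{thm:comparison} for $n+1$ confines
$u$ to an $\ell^1$-ball in ${\mathbb Z}^L$, with integral centre, of radius
$R=\lfloor51m\sqrt L\rfloor$. For large $g$ we have $R\geq L$, and the
number of points of this ball is at most:
$$
2^L\binom{R+L}L\,\leq\,\Big(\frac{4eR}L\Big)^L\,\leq\,
\Big(\frac{555\,m}{\sqrt L}\Big)^L
$$

Now fix a vector $u$ that occurs. It determines $f$ at the multiples of
$1/(2L)$ in $[0,1/2]$. By the second formula of~(\ref{eq:f}) and induction
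on the denominator, it determines $f$ at all multiples of $1/L$, and hence
the $\ell_j$. The integers $f(j/L)$ divide $[0,g]$ into intervals of lengths
$\ell_j$. By the first formula of~(\ref{eq:f}), $\nu$ increases by $u_j$
along the $j$-th interval. Thus the number of final types with the given $u$
is at most:
\begin{equation}\label{eq:binomials}
\prod_{j=1}^L\binom{\ell_j}{u_j}\,\leq\,2^g\prod_{j=1}^L(\ell_j+1)^{-1/2}
\end{equation}

By~(\ref{eq:S}) and~(\ref{eq:dimW}), each successive quotient of $W^n$ has
dimension at least $S/L-b$, which is at least $g/(2L)$ for large $g$. Let
$\beta$ be the number of indices with $\ell_j<g/(4L)$. By
Theorem~\ref{thm:comparison}:
$$
\beta\,\leq\,36m\sqrt L\cdot\frac{4L}g\,\leq\,72L\sqrt{m/g}
$$
Since $g/(4L)<2m$, it follows that $(g/(4L))^{\beta/2}\leq2^L$ for large
$g$. Therefore~(\ref{eq:binomials}) is at most:
$$
2^g\Big(\frac{4L}g\Big)^{(L-\beta)/2}\,\leq\,2^g\Big(4\sqrt{L/g}\Big)^L
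$$

Multiplying the three bounds, the number of final types is at most:
$$
2^g\,e^{3\sqrt g}\Big(\frac{2220\,m}{\sqrt g}\Big)^L\,=\,
2^g\,e^{3\sqrt g}\,(0.222)^L
$$
The claim follows because $L>1250\sqrt g$.
\end{proof}

\begin{thm}\label{thm:smooth}
Let $J(g)$ be the number of final types of curves of genus $g$ over $k$.
There are absolute constants $C_0,c_0>0$ such that:
$$
J(g)\,\leq\,C_0\,2^ge^{-c_0\sqrt g}\qquad\text{for all }g\geq1
$$
\end{thm}

\begin{proof}
We may assume that $g$ is large. Let $m=10^{-4}\sqrt g$ and $T=m/64$. For a
uniformly random final type, $2\nu(i)-i$ is a sum of $i$ independent random
signs. By Hoeffding's inequality it exceeds $\sqrt{Ti}$ with probability at
most $e^{-T/2}$. Hence at most $2^g\,g\,e^{-T/2}$ final types
violate~(\ref{eq:balanced}).

By Proposition~\ref{prop:small}, any curve whose type
satisfies~(\ref{eq:balanced}) is one of those considered in
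Proposition~\ref{prop:count}. Consequently:
$$
J(g)\,\leq\,2^g\big(g\,e^{-m/128}+e^{-\sqrt g}\big)
$$
and one may take $c_0=10^{-7}$.
\end{proof}

\subsection{The closed Torelli locus}\hfill

The closed Torelli locus is the closure in $\Ag$ of the locus of Jacobians
of curves. Its points are products of Jacobians (\cite{Ho}).

\begin{thm}\label{thm:closed}
There are absolute constants $C,c>0$ such that, for every $g\geq1$, at most
$C\,2^ge^{-c\sqrt g}$ of the $2^g$ Ekedahl--Oort strata of $\Ag$ in
characteristic two meet the closed Torelli locus.
\end{thm}

\begin{proof}
Let $\bar J(g)$ be the number of these strata. The $2$-torsion of a product
of Jacobians is determined by the multiset of the final types of its
factors. If the factors have dimensions $h_1,\dots,h_t$, then
$\sqrt g\leq\sqrt{h_1}+\dots+\sqrt{h_t}$. Set $c=c_0/2$, where
$c_0=10^{-7}$, and $\theta_h=2^{-h}e^{c\sqrt h}$. Then
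$2^{-g}e^{c\sqrt g}\leq\theta_{h_1}\cdots\theta_{h_t}$. Summing over all
finite multisets of final types of curves, we get:
$$
\bar J(g)\,2^{-g}e^{c\sqrt g}\,\leq\,\prod_{h\geq1}(1-\theta_h)^{-J(h)}
$$
We have $\theta_h\leq2/3$ for all $h$, and Theorem~\ref{thm:smooth} gives
$\sum_hJ(h)\theta_h\leq C_0\sum_he^{-c\sqrt h}<\infty$. Hence the product is
bounded by an absolute constant $C$.
\end{proof}

\begin{rem}
The characteristic is used decisively in Proposition~\ref{prop:double}. For
$p>2$ the sheaf $B_X$ has rank $p-1$, an $a$-number close to $g/2$ is no
longer nearly extremal in Clifford's theorem, and we have no substitute for
the chain $W(x)$. The analogue of Theorem~\ref{thm:closed} in odd
characteristic is therefore left open.
\end{rem}

\end{document}
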